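\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\co}{\colon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\bb}{\mathcal{B}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\zz}{\mathcal{Z}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cone}{\mathrm{cone}}
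\newcommand{\FP}{\mathrm{FPdim}}
\newcommand{\lev}{\mathrm{ev}}
\newcommand{\lcoev}{\mathrm{coev}}
\newcommand{\labela}{\renewcommand{\labelenumi}{{\rm (\alph{enumi})}}}

\begin{document}

\title{Polynomial growth of cohomology for finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The derived state spaces of non-semisimple (2+1)-TQFTs are Ext groups in finite tensor categories, which Etingof and Ostrik conjectured to be finitely generated. We prove the growth estimate predicted by their conjecture: in every finite tensor category of characteristic zero, Ext groups grow at most polynomially. The proof constructs residue fields for braided finite tensor categories and establishes a periodicity theorem at each of them. It follows that the Hilbert series of any finite dimensional Nichols algebra over a finite group is a product of cyclotomic polynomials in characteristic zero.
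\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Costantino, Geer, Patureau-Mirand, and Virelizier~\cite{CGPV1} showed that chromatic maps exist in every finite tensor category. Every spherical finite tensor category $\cc$ therefore defines a non-compact (2+1)-TQFT~\cite{CGPV2}. Its state spaces are dual to spaces of morphisms in the center $\zz(\cc)$, see~\cite{MSWY}. Replacing morphisms by Ext groups gives the derived state spaces studied in~\cite{LMSS,SW,Ne}. These are in general infinite dimensional, and quantum field theory suggests that they are governed by a finite dimensional variety of vacua~\cite{CDGG}. The algebraic form of this expectation is the conjecture of Etingof and Ostrik~\cite{EO}: for any finite tensor category, the algebra $\Ext^\bullet(\un,\un)$ and its modules $\Ext^\bullet(\un,X)$ are finitely generated.

The conjecture has been proved for particular families, using their structure. These include finite group schemes~\cite{FS}, small quantum groups~\cite{GK}, pointed Hopf algebras over abelian groups~\cite{MPSW,AAPW}, the smallest noncommutative Fomin--Kirillov algebra~\cite{SV}, and various duals and centers~\cite{NP}. Finite generation implies that Ext groups grow polynomially, the rate of growth being the dimension of the support variety~\cite{BPW}. To our knowledge, nothing better than the obvious exponential bound was available for an arbitrary finite tensor category, or even for an arbitrary finite dimensional complex Hopf algebra.

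Our main result (Theorem~\ref{thm-main}) is that Ext groups grow polynomially in every finite tensor category of characteristic zero. In other words, all objects have finite complexity. As in~\cite{CGPV1}, no braiding, pivotal structure, or fiber functor is assumed, and the central Hopf monad is used to pass to the center. We do not prove finite generation itself. In positive characteristic we treat only Hopf algebras whose characteristic is large compared with their dimension.

Three corollaries follow. The bound is uniform over all Hopf algebras of a given dimension (Corollary~\ref{cor-Hopf}). The Hilbert series of a finite dimensional Nichols algebra over a finite group is a product of cyclotomic polynomials (Corollary~\ref{cor-Nichols}), a fact which had been observed on the known examples~\cite{LL}. Finally, the derived state spaces of any modular category grow polynomially, with a degree independent of the genus (Corollary~\ref{cor-TQFT}).

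The proof rests on two theorems about a braided finite tensor category. Theorem~\ref{thm-residue} says that its homological residue fields, in the sense of Balmer, Krause, and Stevenson~\cite{BKS,Ba}, are braided tensor categories. Theorem~\ref{thm-periodic} says that each residue field of the stable category supports a complex which is periodic there. Several ideas are borrowed. Linear relations among permutation braids were used to obtain rigidity by Etingof and Penneys~\cite{EP}; see McRae~\cite{Mc} for a non-semisimple rigidity theorem related to our Lemma~\ref{lem-rigid}. Our use of partitions adapts the theory of Schur functors of Deligne~\cite{De} and Mazza~\cite{Maz} to braided categories. Residue fields for rational commutative ring spectra were constructed by Mathew~\cite{Mat}. Cutting a periodic object out of a tensor power by an idempotent goes back to the construction of J.~Smith in stable homotopy theory~\cite{HS}.

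Section~\ref{sect-results} contains the definitions and statements. The proofs are in Section~\ref{sect-proofs}.

\section{Growth of cohomology}\label{sect-results}

Unless otherwise stated, $\kk$ is an algebraically closed field of characteristic zero, and categories, functors, and monoidal products are $\kk$-linear.

\subsection{Conventions on monoidal categories}
We follow~\cite{EGNO} and omit associativity and unit constraints. The left dual of an object $X$ is denoted by $X^*$, with $\lev_X\co X^*\otimes X\to\un$ and $\lcoev_X\co\un\to X\otimes X^*$. In a braided category, an object with a left dual also has a right dual and is called \emph{rigid}. In an abelian braided category, a rigid object is \emph{flat}, meaning that tensoring with it is exact.

By a \emph{braided tensor category} we mean an abelian rigid braided category whose unit is simple and whose objects have finite length. The field $\End(\un)$ may be larger than $\kk$. In such a category, the monoidal product of two nonzero objects, or of two nonzero morphisms, is nonzero. An object is \emph{transparent} if its double braiding with every object is the identity. Denoting the braiding by $c$, we set
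$$
\dim X=\lev_X\, c_{X,X^*}\,\lcoev_X\in\End(\un).
$$
This scalar is preserved by braided monoidal functors and is additive on short exact sequences (see \cite[Section 4.7]{EGNO}).

\subsection{Finite tensor categories}
A \emph{finite tensor category} is a rigid monoidal category with simple unit which is equivalent, as a linear category, to the category of finite dimensional modules over a finite dimensional algebra. Its projective and injective objects coincide. The Frobenius--Perron dimension $\FP$ is multiplicative, is invariant under duality, and bounds the length of objects.

\begin{thm}\label{thm-main}
For any finite tensor category $\cc$ over $\kk$, there are integers $a,r\geq0$ such that for all $X,Y\in\cc$ and $n\geq0$,
$$
\dim_\kk\Ext^n_\cc(X,Y)\leq a\,\FP(X)\,\FP(Y)\,(n+1)^r.
$$
\end{thm}
We prove Theorem~\ref{thm-main} in Section~\ref{proof-main}.

The projective cover of a simple object $S$ has multiplicity $\dim_\kk\Ext^n_\cc(X,S)$ in the $n$-th term of the minimal projective resolution of $X$. So the theorem says that minimal projective resolutions grow polynomially. The same then holds in every exact $\cc$-module category, since tensoring an object with a projective resolution of $\un$ gives a projective resolution of that object.

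\subsection{Residue functors}\label{sect-residue}
Let $\bb$ be a braided finite tensor category. Denote by $\TT_0$ the homotopy category of bounded complexes in $\bb$. For an even integer $N>0$, denote by $\TT_N$ the homotopy category of $\Z/N\Z$-graded complexes in $\bb$. Let $\TT$ be any one of these categories. It is triangulated, rigid, and braided (with the Koszul sign rule). Its exact triangles come, up to isomorphism, from termwise split short exact sequences. A \emph{thick ideal} of $\TT$ is a triangulated subcategory stable under retracts and under tensoring with arbitrary objects.

We recall the following construction from~\cite{BKS,Ba}. The category $\aaa$ of finitely presented contravariant linear functors on $\TT$ is abelian, and the Yoneda embedding $h\co\TT\to\aaa$ is homological. The objects $h(X)$ are projective and injective. Every object of $\aaa$ is the cokernel of a morphism between such objects and embeds into one of them. The monoidal product of $\TT$ extends to a right exact braided monoidal product on $\aaa$. A \emph{Serre ideal} is a Serre subcategory $\MM$ stable under tensoring with arbitrary objects. Since the $h(X)$ are flat, $\aaa/\MM$ inherits a right exact braided monoidal product. None of this requires the braiding to be symmetric.

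A \emph{residue functor} of $\TT$ is a composite
$$
F\co\TT\xrightarrow{\;h\;}\aaa\longrightarrow\KK=\aaa/\MM,
$$
where $\MM$ is a maximal proper Serre ideal. It is homological and braided monoidal. The next lemma is a form of Balmer's nilpotence theorem~\cite{Ba}.

\begin{lem}\label{lem-exist}\leavevmode
\begin{enumerate}
\labela
\item Let $\mathcal{S}$ be a class of nonzero morphisms of $\TT$ with source $\un$, containing $\id_\un$ and stable under $\otimes$ up to isomorphism. Then some residue functor sends all elements of $\mathcal{S}$ to monomorphisms.
\item Let $\JJ$ be a thick ideal of $\TT$, and let $\Sigma$ be a class of objects which is disjoint from $\JJ$, contains $\un$, and is stable under $\otimes$. Then some residue functor kills $\JJ$ and kills no object of $\Sigma$.
\end{enumerate}
\end{lem}
We prove Lemma~\ref{lem-exist} in Section~\ref{proof-exist}.

Call a residue functor of $\TT_0$ \emph{stable} if it kills the acyclic complexes and the projective objects of $\bb$. Such functors play for $\bb$ the role of the Duflo--Serganova functors~\cite{DS} for Lie superalgebras.

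\begin{thm}\label{thm-residue}
For any residue functor $F\co\TT\to\KK$, the category $\KK$ is a braided tensor category. If $\TT=\TT_0$ and $F$ is stable, then the invertible object $F(\un[1])$ has finite order and $\KK$ has finitely many simple objects up to isomorphism.
\end{thm}
We prove Theorem~\ref{thm-residue} in Section~\ref{proof-residue}.

An isomorphism $F(\un[-N])\cong\un$ need not come from morphisms of complexes. The next theorem obtains one which does, at the cost of replacing $\un$ with another complex.

\begin{thm}\label{thm-periodic}
For any stable residue functor $F$, there are an even integer $N>0$ and morphisms
$$
Y\longrightarrow Y'\longleftarrow Y[-N]
$$
of $\TT_0$ whose cones are killed by $F$, with $F(Y)\neq0$.
\end{thm}
We prove Theorem~\ref{thm-periodic} in Section~\ref{proof-periodic}.

\subsection{The case of Hopf algebras}
Theorem~\ref{thm-main} applies to the modules over any finite dimensional Hopf or quasi-Hopf algebra. Its proof also gives a uniform bound, valid in large characteristic.

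\begin{cor}\label{cor-Hopf}
For every $d\geq1$ there is an integer $r$ with the following property. If $H$ is a Hopf algebra of dimension $d$ over a field $K$ whose characteristic is zero or greater than $r$, then $\dim_K\Ext^n_H(K,K)\leq r(n+1)^r$ for all $n\geq0$.
\end{cor}
We prove Corollary~\ref{cor-Hopf} in Section~\ref{proof-Hopf}.

\begin{cor}\label{cor-Nichols}
Let $H$ be a finite dimensional Hopf algebra over $\kk$. Let $R=\bigoplus_{i\geq0}R_i$, with $R_0=\kk$, be a finite dimensional graded Hopf algebra in the category of Yetter--Drinfeld $H$-modules, for instance a Nichols algebra. Then $h_R(t)=\sum_i\dim_\kk(R_i)\,t^i$ is a product of cyclotomic polynomials.
\end{cor}
\begin{proof}
The bosonization $R\#H$ is a finite dimensional Hopf algebra which is free over $R$. Restrict to $R$ the minimal projective resolution of its trivial module. By Theorem~\ref{thm-main}, the dimension of $\Tor_n^R(\kk,\kk)$ is polynomially bounded. This space lies in internal degrees $\geq n$, and
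$$
h_R(t)^{-1}=\sum_{n\geq0}(-1)^n\,h_{\Tor^R_n(\kk,\kk)}(t).
$$
So the power series $h_R(t)^{-1}$ has polynomially bounded coefficients, and all roots of $h_R$ have modulus $\geq1$. Since $h_R$ has integer coefficients and $h_R(0)=1$, the product of these moduli is $\leq1$. Thus $h_R$ is monic and its roots lie on the unit circle. They are roots of unity by Kronecker's theorem.
\end{proof}

\subsection{The case of spherical and modular categories}
Let $\bb$ be a modular category, not necessarily semisimple, with coend $\mathbb{L}=\int^{X\in\bb}X^*\otimes X$. Its derived state spaces in genus $g$ are, up to duality, the spaces $\Ext^n_\bb(\mathbb{L}^{\otimes g},\un)$, see~\cite{LMSS,SW}. When $\bb$ is the center of a spherical finite tensor category, degree $n=0$ gives the state spaces of the TQFT defined by chromatic maps~\cite{CGPV2,MSWY}. The following is immediate from Theorem~\ref{thm-main}.

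\begin{cor}\label{cor-TQFT}
There are integers $a,r$ depending only on $\bb$ such that for all $g,n\geq0$,
$$
\dim_\kk\Ext^n_\bb(\mathbb{L}^{\otimes g},\un)\leq a\,\FP(\mathbb{L})^g\,(n+1)^r.
$$
In particular, the graded dimension $\sum_n\dim_\kk\Ext^n_\bb(\mathbb{L}^{\otimes g},\un)\,t^n$ converges for $|t|<1$.
\end{cor}

\section{Proofs}\label{sect-proofs}

After proving Lemma~\ref{lem-exist}, we develop two tools: a rigidity lemma (Section~\ref{sect-moderate}) and a set of partitions attached to each object (Section~\ref{sect-partitions}). We then prove Theorems~\ref{thm-residue}, \ref{thm-periodic}, and~\ref{thm-main} in this order, and end with Corollary~\ref{cor-Hopf}.

\subsection{Proof of Lemma~\ref*{lem-exist}}\label{proof-exist}
(a) Let $\MM_0$ consist of the objects $M\in\aaa$ such that $h(s)\otimes\id_M=0$ for some $s\co\un\to Z$ in $\mathcal{S}$. This class is stable under quotients and under tensoring with any object. It is stable under subobjects because $h(Z)$ is flat. If $s$ kills $M/M'$ and $s'$ kills $M'$, then $s\otimes s'$ kills $M$. So $\MM_0$ is a Serre ideal, and it does not contain $\un$. By Zorn's lemma, it lies in a maximal proper Serre ideal $\MM$. For $s\in\mathcal{S}$, the kernel $I$ of $h(s)$ is killed by $s$, since $h(Z)\otimes I$ embeds into $h(Z)$. Hence $h(s)$ becomes a monomorphism in $\aaa/\MM$.

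(b) Let $\mathcal{S}$ consist of the morphisms $s\otimes\lcoev_U$, where $U\in\Sigma$ and $s$ has source $\un$ and cone in $\JJ$. In the monoidal category $\TT/\JJ$, the morphism $s$ is invertible and $U\neq0$. So these morphisms are nonzero. Let $F$ be given by (a). Then $F(U)\neq0$ for $U\in\Sigma$. For $X\in\JJ$, the morphism $\un\to\cone(\lev_X)$ belongs to $\mathcal{S}$. Therefore $F(\lev_X)=0$, and so $F(X)=0$. \qed

\subsection{Moderate objects}\label{sect-moderate}
Let $B_m$ be the braid group, with generators $\sigma_1,\dots,\sigma_{m-1}$. For $w\in S_m$, let $T_w\in B_m$ be the positive braid given by a reduced word for $w$. Call an object $X$ of a braided category \emph{moderate} if the dimension of the image of $\kk B_m$ in $\End(X^{\otimes m})$ is bounded by an exponential function of $m$. In that case, the $m!$ endomorphisms $T_w$ of $X^{\otimes m}$ are linearly dependent for large $m$.

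We have $\dim_\kk\End_\bb(M^{\otimes m})\leq\FP(M)^{2m}$ for $M\in\bb$. Hence all objects of $\TT$ are moderate, already at the level of chain maps. Moderateness is preserved by braided monoidal functors, and by passing to quotients when $\otimes$ is right exact.

\begin{lem}\label{lem-rigid}
Let $\LL$ be an abelian braided category with right exact monoidal product and simple unit, in which all rigid objects are moderate. Then the rigid objects are stable under kernels and cokernels, and they form a braided tensor category.
\end{lem}
\begin{proof}
Let $\varphi\co X\to Y$ be a nonzero morphism between rigid objects. Let $n\geq2$ be minimal such that the morphisms $T_w\varphi^{\otimes n}$, $w\in S_n$, are linearly dependent. Set $\tau_j=\sigma_j\cdots\sigma_{n-1}$ for $1\leq j\leq n$, so that $\tau_n=1$. Each $T_w$ is uniquely of the form $\tau_jT_{w'}$ with $w'\in S_{n-1}$. A nontrivial relation thus reads
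$$
\sum_{j\geq i}\tau_j\,r_j\,\varphi^{\otimes n}=0,
$$
where the $r_j$ are linear combinations of the $T_{w'}$ and $r_i\neq0$. By minimality of $n$, the morphism $R=r_i\varphi^{\otimes(n-1)}$ is nonzero. As in~\cite{EP}, we have for $j>i$:
$$
\tau_i^{-1}\tau_j=(\sigma_{j-1}\cdots\sigma_{n-2})\,\sigma_{n-1}^{-1}\,(\sigma_{n-2}^{-1}\cdots\sigma_i^{-1}).
$$
So $R\otimes\varphi$ is a linear combination of morphisms $b\,\sigma_{n-1}^{-1}b'\varphi^{\otimes n}$ with $b,b'\in B_{n-1}$. By naturality of the braiding, such a morphism equals
$$
(\id\otimes\varphi)\,(b\otimes\id_X)\,(\varphi^{\otimes(n-2)}\otimes c_{Y,X}^{-1})\,(b'\otimes\id_Y)\,(\id\otimes\varphi).
$$
Set $U=(Y^{\otimes(n-1)})^*\otimes X^{\otimes(n-1)}$ and $\varepsilon=\lev\,(\id\otimes R)\co U\to\un$. Then $\varepsilon$ is nonzero, hence an epimorphism, and the above provides $\psi\co U\otimes Y\to X$ such that
$$
\varepsilon\otimes\varphi=\varphi\,\psi\,(\id_U\otimes\varphi).
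$$
Let $\pi\co Y\to Q$ be the cokernel of $\varphi$. The morphism $\varepsilon\otimes\id_Y-\varphi\psi$ induces $s\co U\otimes Q\to Y$ with $\pi s=\varepsilon\otimes\id_Q$.

We claim that $Q$ is flat. Let $j$ be a monomorphism and let $\kappa$ be the kernel of $\id_Q\otimes j$. The composite of $(s\otimes\id)(\id_U\otimes\kappa)$ with the monomorphism $\id_Y\otimes j$ vanishes. So $(s\otimes\id)(\id_U\otimes\kappa)=0$. Composing with $\pi\otimes\id$ gives $\varepsilon\otimes\kappa=0$, whence $\kappa=0$.

For any $M\in\LL$, the internal Hom object $[Q,M]$ exists and is the kernel of $\id_M\otimes\varphi^*$. Since $Q$ is flat, the canonical morphism $Q\otimes[Q,\un]\to[Q,Q]$ is therefore invertible. This means that $Q$ is rigid, with dual $\ker\varphi^*$. Every morphism between rigid objects is a dual morphism, so kernels are rigid too. The rigid objects thus form an abelian rigid category with simple unit.

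Finally, let $0=X_0\subsetneq X_1\subsetneq\dots\subsetneq X_m\subset X$ in this category. The braid $T_w$ maps $X_1\otimes\dots\otimes X_m$ isomorphically onto $\bigotimes_iX_{w^{-1}(i)}$. For $v\in S_m$, the image of the latter in $\bigotimes_iX/X_{v^{-1}(i)-1}$ is nonzero if and only if $w^{-1}(i)\geq v^{-1}(i)$ for all $i$, that is, $w=v$. So the $T_w$ are linearly independent on $X^{\otimes m}$. This bounds $m$, and $X$ has finite length.
\end{proof}

\subsection{Braid group actions and partitions}\label{sect-partitions}
All the group actions below factor through finite dimensional quotients of the group algebra. Let a group $\Gamma$ act on an object $M$ of an abelian category. We say that a simple finite dimensional $\kk\Gamma$-module $V$ \emph{occurs} in $M$ if the annihilator of $M$ in $\kk\Gamma$ annihilates $V$. We use two facts.
\begin{itemize}
\item[(O1)] Let $\Lambda$ be a finite dimensional quotient of $\kk\Gamma$ acting on $M$ and $V$, and let $e\in\Lambda$ be a primitive idempotent with $eV\neq0$. Then $V$ occurs in $M$ if and only if $eM\neq0$. In particular, $V$ occurs in an extension if and only if it occurs in the subobject or in the quotient.
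\item[(O2)] Let $\Gamma'\subset\Gamma$ have finite index and act on $M'$. Then $V$ occurs in $\Ind_{\Gamma'}^\Gamma M'$ if and only if some simple constituent of $V|_{\Gamma'}$ occurs in $M'$.
\end{itemize}
Fact (O1) holds because $V$ is the only simple $\Lambda$-module not killed by $e$. For (O2), the radical filtration reduces us to $M'=V'\otimes M''$, with $V'$ a simple module and trivial action on $M''$. In characteristic zero, $\Ind_{\Gamma'}^\Gamma V'$ and $V|_{\Gamma'}$ are semisimple by the theorems of Clifford and Maschke. So (O2) follows from Frobenius reciprocity.

Let $\RR$ be a braided tensor category whose objects are moderate. Assume given a transparent invertible object $L$ with $c_{L,L}=-\id$, and write
$$
X^{p|q}=X^{\oplus p}\oplus(L\otimes X)^{\oplus q}.
$$
For a partition $\lambda$ of $m$, view the Specht module $V_\lambda$ as a $\kk B_m$-module. For $X\in\RR$, set
$$
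\Phi(X)=\{\lambda\mid V_\lambda\text{ occurs in }X^{\otimes|\lambda|}\}.
$$
Restriction from $B_m$ to $B_{m-1}$ shows that $\Phi(X)$ is stable under removing boxes. Since $X$ is moderate and $\dim_\kk\kk S_m=m!$, the set $\Phi(X)$ misses some partition, and hence all larger ones. So only finitely many rows have unbounded length on $\Phi(X)$. Denote their number by $\rho(X)$. Define $\rho'(X)$ in the same way using columns.

\begin{lem}\label{lem-Phi}\leavevmode
\begin{enumerate}
\labela
\item The set $\Phi(X)$ depends only on the composition factors of $X$, counted with multiplicities.
\item We have $\rho(X\oplus\un^{p|q})=\rho(X)+p$ and $\rho'(X\oplus\un^{p|q})=\rho'(X)+q$.
\item For any transparent $H\in\RR$, there are integers $p,q\geq0$ such that $\dim H=p-q$ and $\Phi((X\otimes H)\oplus M)=\Phi(X^{p|q}\oplus M)$ for all $X,M\in\RR$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) If $X$ is an extension of $X''$ by $X'$, then $X^{\otimes m}$ has a $B_m$-stable filtration with associated graded object $(X'\oplus X'')^{\otimes m}$. Apply (O1).

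(b) Let $B_{i,j}\subset B_{i+j}$ be the preimage of $S_i\times S_j$. For all $X,M\in\RR$,
\begin{equation}\label{eq-ind}
(X\oplus M)^{\otimes m}\cong\bigoplus_{i+j=m}\Ind_{B_{i,j}}^{B_m}\bigl(X^{\otimes i}\otimes M^{\otimes j}\bigr).
\end{equation}
If $M=\un$ (respectively $M=L$), then $B_{i,j}$ acts through its quotient $B_i\times S_j$, and $S_j$ acts trivially (respectively by the sign). By (O2) and Pieri's rule, $\Phi(X\oplus M)$ is obtained from $\Phi(X)$ by adding all horizontal (respectively vertical) strips. Adding horizontal strips increases $\rho$ by one and preserves $\rho'$, and symmetrically for vertical strips.

(c) The object $H$ generates a symmetric tensor category over the field $\End(\un)$. Each of its objects is killed by some Schur functor $\mathbb{S}_\lambda$. By Deligne's theorem \cite[Th\'eor\`eme 0.6]{De}, after extending scalars to an algebraic closure, such a category has an exact faithful symmetric monoidal functor to super vector spaces. Let $p|q$ be the dimension of the image of $H$. Then $\dim H=p-q$ and $\Phi(H)=\Phi(\un^{p|q})$.

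Now $H^{\otimes i}\cong\bigoplus_{|\mu|=i}V_\mu\otimes\mathbb{S}_\mu H$. Since $H$ is transparent, \eqref{eq-ind} gives
$$
\bigl((X\otimes H)\oplus M\bigr)^{\otimes m}\cong\bigoplus_{i+j=m}\;\bigoplus_{|\mu|=i}\Ind_{B_{i,j}}^{B_m}\bigl(X^{\otimes i}\otimes M^{\otimes j}\otimes V_\mu\bigr)\otimes\mathbb{S}_\mu H,
$$
with trivial action on the last factor. Tensoring with a nonzero object does not change annihilators. So $\Phi((X\otimes H)\oplus M)$ depends on $H$ only through $\{\mu\mid\mathbb{S}_\mu H\neq0\}=\Phi(H)$, and we may replace $H$ with $\un^{p|q}$.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm-residue}}\label{proof-residue}
The main point is that the unit of $\KK$ is simple. Every subobject of $\un$ in $\KK$ is the image of $F(f)$ for some $f\co W\to\un$ in $\TT$. Complete $f$ to an exact triangle
\begin{equation}\label{eq-triangle}
W\xrightarrow{\;f\;}\un\xrightarrow{\;g\;}Z\longrightarrow W[1].
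\end{equation}
We must show that $F(f)=0$ or $F(g)=0$.

\begin{lem}\label{lem-nilp}
If $F(f)$ and $F(g)$ are nonzero, then $F(f^{\otimes n})=0$ and $F(g^{\otimes n})=0$ for large $n$.
\end{lem}
\begin{proof}
As in Section~\ref{proof-exist}, the objects of $\KK$ killed by a tensor power of $F(g)$ form a Serre ideal. It contains the kernel of $F(g)$, which is nonzero. By maximality of $\MM$, it contains $\un$. Likewise, the objects killed by a tensor power of $F(f)$ form a Serre ideal which contains the nonzero cokernel of $F(f)$.
\end{proof}

Thus every proper subobject $I$ of $\un$ in $\KK$ is nilpotent: the morphism $I^{\otimes n}\to\un$ vanishes for large $n$. A sum of two nilpotent subobjects is nilpotent, and hence proper. Let $\nn$ be the directed union of the proper subobjects of $\un$, taken in the ind-completion of $\KK$. Objects of $\KK$ are finitely presented there, so $\nn\neq\un$, and $\bar{\un}=\un/\nn$ is simple.

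Let $\LL$ be the category of ind-objects $M$ such that $\nn\otimes M\to M$ vanishes. It is stable under subobjects, quotients, and sums. It is braided, with right exact monoidal product and simple unit $\bar{\un}$. The functor $\bar{\un}\otimes-\co\KK\to\LL$ is right exact and braided monoidal. It kills no nonzero object $Q$. Indeed, if $Q=\nn Q$, then $Q=IQ$ for some nilpotent $I$, and so $Q=0$.

For $X\in\TT$, write $\bar{X}=\bar{\un}\otimes F(X)$. Any $M\in\LL$ is a directed union of quotients $M_\alpha$ of such objects. If $M$ is rigid, then $\lcoev_M$ factors through some $M_\alpha\otimes M^*$, and so $M=M_\alpha$. Hence the rigid objects of $\LL$ are moderate. By Lemma~\ref{lem-rigid}, they form a braided tensor category $\RR$. We apply Section~\ref{sect-partitions} to $\RR$ with $L=\overline{\un[1]}$, and write $\Phi(X)$ for $\Phi(\bar{X})$.

Let $G$ be the Grothendieck ring of $\TT$ with respect to direct sums. Denote by $\langle X\rangle$ the class of $X$ and set $\ell=\langle\un[1]\rangle$. For $x,y\in G$, write $x\preceq y$ if $y-x=\langle B\rangle-\langle A\rangle$ for some $A,B\in\TT$ such that
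$$
\Phi(A\oplus M)\subset\Phi(B\oplus M)\quad\text{for all }M\in\TT.
$$
This is a preorder compatible with addition, and $0\preceq\langle X\rangle$ for all $X$. Write $x\equiv y$ if $x\preceq y\preceq x$.

\begin{lem}\label{lem-order}\leavevmode
\begin{enumerate}
\labela
\item If $a,b\in\Z$ and $0\preceq a+b\ell$, then $a\geq0$ and $b\geq0$.
\item For any exact triangle $X'\to X\to X''\xrightarrow{\partial}X'[1]$, we have $\langle X\rangle\preceq\langle X'\rangle+\langle X''\rangle$. If $F(\partial)=0$, then $\langle X\rangle\equiv\langle X'\rangle+\langle X''\rangle$.
\item Given the triangle \eqref{eq-triangle}, there are $a,b\in\Z$ with $a-b=1$ such that for all $X\in\TT$,
$$
\langle X\rangle\bigl(\langle Z\rangle-\ell\langle W\rangle\bigr)\equiv\langle X\rangle(a+b\ell).
$$
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $A,B$ be as in the definition of $\preceq$. Write $a=p-p'$ and $b=q-q'$ with nonnegative integers. Then $B\oplus\un^{p'|q'}\oplus M\cong A\oplus\un^{p|q}\oplus M$ for some $M\in\TT$. By Lemma~\ref{lem-Phi}(b), $a=\rho(\bar{B}\oplus\bar{M})-\rho(\bar{A}\oplus\bar{M})\geq0$. Using $\rho'$ gives $b\geq0$.

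(b) We may assume that the triangle comes from a termwise split short exact sequence. The complex $(X\oplus M)^{\otimes m}$ then has a termwise split $B_m$-stable filtration with associated graded complex $E=(X'\oplus X''\oplus M)^{\otimes m}$. If $\lambda\in\Phi(X\oplus M)$ has size $m$, then $V_\lambda$ occurs in $F((X\oplus M)^{\otimes m})$. Since $F$ is homological, it occurs in $F(E)$. Since $\bar{\un}\otimes-$ kills no nonzero object, it occurs in $\bar{E}$ by (O1). This proves the first claim.

If $F(\partial)=0$, then $0\to F(X')\to F(X)\to F(X'')\to0$ is exact. As $F(X'')$ is flat, $\nn\otimes F(X'')\to F(X'')$ is a monomorphism. By the snake lemma, $0\to\bar{X}'\to\bar{X}\to\bar{X}''\to0$ is exact. Lemma~\ref{lem-Phi}(a) gives the second claim.

(c) Let $H,H'\in\RR$ be the kernel and the cokernel of $\bar{Z}\to\overline{W[1]}$. Then $H'=\bar{\un}\otimes J$, where the cokernel $J$ of $F(Z)\to F(W[1])$ is a subobject of $F(\un[1])$. Since $J\otimes F(X)$ embeds into $F(\un[1])\otimes F(X)$, the double braiding of $J$ with any $F(X)$ is trivial. Every object of $\RR$ is a quotient of some $\bar{X}$, so $H'$ is transparent. The same argument applied to the dual of \eqref{eq-triangle} shows that $H^*$ is transparent, and hence so is $H$.

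Let $p,q$ and $p',q'$ be attached to $H$ and $H'$ by Lemma~\ref{lem-Phi}(c). The objects $\bar{Z}\oplus H'$ and $\overline{W[1]}\oplus H$ have the same composition factors. By Lemma~\ref{lem-Phi}(a) and (c), for all $X,M\in\TT$,
$$
\Phi\bigl((X\otimes Z)\oplus X^{p'|q'}\oplus M\bigr)=\Phi\bigl((X\otimes W[1])\oplus X^{p|q}\oplus M\bigr).
$$
This gives the equivalence with $a=p-p'$ and $b=q-q'$. The dimension of a complex depends only on its underlying graded object, so it is additive on exact triangles. Therefore
$$
a-b=\dim H-\dim H'=\dim Z-\dim W[1]=\dim\un=1.\qedhere
$$
\end{proof}

Suppose now that $F(f)$ and $F(g)$ are nonzero. Take $n$ as in Lemma~\ref{lem-nilp} and $a,b$ as in Lemma~\ref{lem-order}(c). Applying Lemma~\ref{lem-order}(b) to the triangles $\un\to Z\to W[1]$ and $Z\to W[1]\to\un[1]$ gives
$$
-\ell\preceq a+b\ell\preceq1.
$$
By Lemma~\ref{lem-order}(a), $0\leq a\leq1$ and $-1\leq b\leq0$. Since $a-b=1$, there are two cases.

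Assume that $(a,b)=(1,0)$, and let $C$ be the cone of $g^{\otimes n}$. The morphism $g^{\otimes n}$ is the composite of the morphisms $\id_{Z^{\otimes i}}\otimes g$ for $0\leq i<n$, whose cones are $Z^{\otimes i}\otimes W[1]$. So
$$
\langle Z\rangle^n\overset{(i)}{\preceq}\langle C\rangle\overset{(ii)}{\preceq}\sum_{i<n}\langle Z\rangle^i\,\ell\langle W\rangle\overset{(iii)}{\equiv}\sum_{i<n}\bigl(\langle Z\rangle^{i+1}-\langle Z\rangle^i\bigr)=\langle Z\rangle^n-1.
$$
Step $(i)$ uses $F(g^{\otimes n})=0$ and Lemma~\ref{lem-order}(b), step $(ii)$ uses the octahedral axiom and Lemma~\ref{lem-order}(b), and step $(iii)$ is Lemma~\ref{lem-order}(c).

Assume that $(a,b)=(0,-1)$, and let $D=\cone(f^{\otimes n})[-1]$. The same argument, with Lemma~\ref{lem-order}(c) applied to $X=W^{\otimes i}[-1]$, gives
$$
\langle W\rangle^n\preceq\langle D\rangle\preceq\sum_{i<n}\langle W\rangle^i\,\ell^{-1}\langle Z\rangle\equiv\sum_{i<n}\bigl(\langle W\rangle^{i+1}-\langle W\rangle^i\bigr)=\langle W\rangle^n-1.
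$$
In both cases $0\preceq-1$, contradicting Lemma~\ref{lem-order}(a). Hence the unit of $\KK$ is simple.

Every object of $\KK$ is the cokernel of a morphism $F(X)\to F(Y)$, and in particular is moderate. By Lemma~\ref{lem-rigid}, $\KK$ is a braided tensor category.

Finally, assume that $F$ is stable and set $L=F(\un[1])$. Let $S$ be the direct sum of representatives of the simple objects of $\bb$. Since $F$ kills acyclic complexes, it turns short exact sequences of $\bb$ into long exact sequences. So for $X\in\bb$, every composition factor of $F(X)$ is one of $F(S)$. Let $\Omega^n\in\bb$ be the $n$-th syzygy of $\un$. Since $F$ kills projective objects, $F(\Omega^n)\cong L^{-n}$. Thus all the simple objects $L^{-n}$, $n\geq0$, are composition factors of $F(S)$. As $F(S)$ has finite length, $L$ has finite order. Every simple object of $\KK$ is a composition factor of some $L^n\otimes F(S)$, so there are finitely many of them. \qed

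\subsection{Proof of Theorem~\ref*{thm-periodic}}\label{proof-periodic}
By Theorem~\ref{thm-residue}, there are an even $N>0$ and an isomorphism $\theta\co F(\un[-N])\to\un$. By definition of the quotient $\aaa/\MM$, it is represented by a morphism $A\to h(\un)/B$, where $A\subset h(\un[-N])$, and both $h(\un[-N])/A$ and $B$ lie in $\MM$. Embed $h(\un)/B$ into some $h(Z)$. Since $h(Z)$ is injective, $A\to h(Z)$ extends to $h(\un[-N])$. We obtain chain maps
$$
\gamma\co\un\to Z,\qquad\delta\co\un[-N]\to Z
$$
such that $F(\gamma)$ is a monomorphism and $F(\delta)=F(\gamma)\theta$.

Reduction of degrees modulo $N$ is an exact braided monoidal functor $\TT_0\to\TT_N$, which we omit from the notation. In $\TT_N$, both $\gamma$ and $\delta$ have source $\un$. Let $C\in\TT_N$ be the cone of $\delta-\gamma$, with inclusion $\iota\co Z\to C$.

\begin{lem}\label{lem-lift}
There is a residue functor $F'$ of $\TT_N$ such that $F'(\iota)$ is a monomorphism, and such that $F$ and $F'$ kill the same morphisms of $\TT_0$.
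\end{lem}
\begin{proof}
For bounded complexes $X$ and $Y$, we have
$$
\Hom_{\TT_N}(X,Y)=\bigoplus_{n\in\Z}\Hom_{\TT_0}(X\otimes\un[-nN],Y).
$$
Identify $F(\un[-nN])$ with $\un$ by the $n$-th tensor power of $\theta$. Since $N$ is even, this extends $F$ to a monoidal functor $F_\theta$ on the full subcategory of $\TT_N$ formed by the reductions of bounded complexes. By construction, $F_\theta(\delta-\gamma)=0$.

Set $\eta=\iota\gamma\co\un\to C$. We claim that $s\otimes\eta^{\otimes m}\neq0$ in $\TT_N$ for all $m\geq0$ and all $s\co\un\to U$ in $\TT_0$ with $F(s)\neq0$. This is clear for $m=0$, so let $m\geq1$. As a graded object, $C=Z\oplus\un[1]$, and so
$$
C^{\otimes m}=\bigoplus_{j=0}^mC_j,\qquad C_j=\Ind_{B_{m-j,j}}^{B_m}\bigl(Z^{\otimes(m-j)}\otimes\un[1]^{\otimes j}\bigr).
$$
For $j\geq2$, the braid exchanging two factors $\un[1]$ acts by $-1$. By (O2), the trivial module does not occur in $C_j$. It does occur in $C_0$, because $\gamma^{\otimes m}$ is invariant. Let $e$ be a primitive idempotent of the image of $\kk B_m$ in the chain endomorphisms of $C^{\otimes m}$ which acts by $1$ on the trivial module. Then $e$ fixes $\eta^{\otimes m}$ and maps $C^{\otimes m}$ into the subcomplex $C_0\oplus C_1$. This subcomplex is the cone of
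$$
\Delta=\bigl(\id_Z^{\otimes(i-1)}\otimes(\delta-\gamma)\otimes\id_Z^{\otimes(m-i)}\bigr)_{1\leq i\leq m}\co\bigl(Z^{\otimes(m-1)}\bigr)^{\oplus m}\to Z^{\otimes m}.
$$
Suppose that $s\otimes\eta^{\otimes m}=0$. Composing with $\id_U\otimes e$ shows that $s\otimes\gamma^{\otimes m}$ vanishes in $U\otimes\cone(\Delta)$. So it factors through $\id_U\otimes\Delta$ in $\TT_N$. Applying $F_\theta$ gives $F(s)\otimes F(\gamma)^{\otimes m}=0$, which is impossible in the braided tensor category $\KK$. This proves the claim.

By Lemma~\ref{lem-exist}(a), some residue functor $F'$ of $\TT_N$ sends all the $s\otimes\eta^{\otimes m}$ to monomorphisms. Let $\varphi$ be a morphism of $\TT_0$. If $F(\varphi)\neq0$, then by rigidity we may assume that $\varphi$ has source $\un$, and so $F'(\varphi)\neq0$. If $F(\varphi)=0$, then we may assume that $\varphi$ has target $\un$. The morphism $s\co\un\to\cone(\varphi)$ satisfies $F(s)\neq0$. So $F'(s)$ is a monomorphism and $F'(\varphi)=0$.

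In particular, $F'$ kills the composite of $\delta$ with $Z\to\cone(\gamma)$. As $F'(\gamma)$ is a monomorphism, $F'(\delta)=t\,F'(\gamma)$ for some $t\in\End(\un)$. This ring is a field by Theorem~\ref{thm-residue}. Now $0=F'(\iota(\delta-\gamma))=(t-1)F'(\eta)$ and $F'(\eta)\neq0$, so $t=1$. Thus $F'(\delta-\gamma)=0$ and $F'(\iota)$ is a monomorphism.
\end{proof}

The objects $F(\cone(\gamma))$ and $F(\cone(\delta))$ are both isomorphic to the cokernel $Q$ of $F(\gamma)$. Lemma~\ref{lem-Phi}, applied in $\KK$, gives
$$
\rho(F(Z))=\rho(Q\oplus\un)=\rho(Q)+1.
$$
So there is a partition $\lambda\in\Phi(F(Z))\setminus\Phi(Q)$. Let $m=|\lambda|$.

We now interpolate between the cones of $\gamma$ and $\delta$. Let $\kk[u,v]$ be the polynomial ring with $u$ in cohomological degree $0$ and $v$ in degree $N$. Consider the complex
$$
\bigl(Z\oplus\un[1-N]\bigr)\otimes\kk[u,v]
$$
whose $\kk[u,v]$-linear differential is that of $Z$ on the first summand and $u\delta-v\gamma$ on the second. Give weight $0$ to $Z$, and weight $1$ to $\un[1-N]$, $u$, and $v$. The differential preserves weights. Let $M_j$ be the part of weight $j$ of the $m$-th tensor power of this complex over $\kk[u,v]$. It is a bounded complex in $\bb$ with an action of $B_m$. Multiplications by $u$ and $v$ give equivariant termwise split exact sequences
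\begin{gather*}
0\to M_m\xrightarrow{\;u\;}M_{m+1}\to\cone(\gamma)^{\otimes m}[-(m+1)N]\to0,\\
0\to M_m[-N]\xrightarrow{\;v\;}M_{m+1}\to\cone(\delta)^{\otimes m}\to0.
\end{gather*}
Indeed, modulo $u$, each tensor word with $i$ factors $\un[1-N]$ appears once in $M_{m+1}$, multiplied by $v^{m+1-i}$, and $u\delta-v\gamma$ reduces to $-v\gamma$. The computation modulo $v$ is the same.

The group $B_m$ acts on all these complexes, and on $Z^{\otimes m}$ and $C^{\otimes m}$, through a single finite dimensional algebra $\Lambda$. It is the image of $\kk B_m$ in the endomorphisms of the graded object $(Z\oplus\un[1-N])^{\otimes m}$. Since $\lambda\in\Phi(F(Z))$, the module $V_\lambda$ is a $\Lambda$-module. Pick a primitive idempotent $e\in\Lambda$ with $eV_\lambda\neq0$, and set
$$
Y=eM_m,\qquad Y'=eM_{m+1}.
$$
Up to shift, the cones of $u\co Y\to Y'$ and $v\co Y[-N]\to Y'$ are $e\,\cone(\gamma)^{\otimes m}$ and $e\,\cone(\delta)^{\otimes m}$. They are killed by $F$, by (O1) and because $\lambda\notin\Phi(Q)$.

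It remains to check that $F(Y)\neq0$. The chain map $\iota^{\otimes m}$ factors equivariantly as
$$
Z^{\otimes m}\xrightarrow{\;u^m\;}M_m\xrightarrow{\;u=v=1\;}C^{\otimes m}.
$$
Let $F'$ be as in Lemma~\ref{lem-lift}. Then $F'(\iota^{\otimes m})$ is a monomorphism, so $F'(eZ^{\otimes m})$ embeds into $F'(Y)$. Also $F(eZ^{\otimes m})\neq0$ because $\lambda\in\Phi(F(Z))$. Since $F$ and $F'$ kill the same objects of $\TT_0$, we conclude that $F(Y)\neq0$. \qed

\subsection{Proof of Theorem~\ref*{thm-main}}\label{proof-main}
We first treat a braided finite tensor category $\bb$. Let $\PP$ be the smallest thick ideal of $\TT_0$ which contains the acyclic complexes and the projective objects, and which obeys the following rule.
\begin{itemize}
\item[$(*)$] If $N>0$ and there are morphisms $Y\to Y'\leftarrow Y[-N]$ whose cones $U_1$ and $U_2$ belong to $\PP$, then $Y\in\PP$.
\end{itemize}

\begin{lem}\label{lem-generation}
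The unit object belongs to $\PP$.
\end{lem}
\begin{proof}
Suppose not. By Zorn's lemma, there is a maximal class of objects $\Sigma$ which contains $\un$, is stable under $\otimes$, and is disjoint from $\PP$. By Lemma~\ref{lem-exist}(b), some residue functor $F$ kills $\PP$ and no object of $\Sigma$. This functor is stable. Take $Y\to Y'\leftarrow Y[-N]$ as in Theorem~\ref{thm-periodic}, and let $U$ be the direct sum of the two cones.

Since $F(U)=0$, we have $U\notin\Sigma$. By maximality of $\Sigma$, there are $V\in\Sigma$ and $k\geq1$ with $U^{\otimes k}\otimes V\in\PP$. As $U$ is a retract of $U\otimes U^*\otimes U\cong U^*\otimes U^{\otimes2}$, we may take $k=1$. Rule $(*)$ then gives $Y\otimes V\in\PP$. But $F(Y\otimes V)\cong F(Y)\otimes F(V)$ is nonzero by Theorem~\ref{thm-residue}. This is a contradiction.
\end{proof}

Let $S$ be the direct sum of representatives of the simple objects of $\bb$. For $X\in\TT_0$ and $n\in\Z$, set
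$$
\beta_n(X)=\dim_\kk\Hom_{D^b(\bb)}(S,X[n]).
$$
This number vanishes when $n$ is less than the lowest degree of $X$. Consider the complexes $X$ for which $\beta_n(X)$ is bounded by a polynomial in $n$. They include the acyclic complexes and the projective objects, the latter being injective. They are stable under shifts, cones, and retracts. They form an ideal, because for any bounded complex $U$,
\begin{equation}\label{eq-tensor}
\beta_n(U\otimes X)\leq\sum_j\mathrm{length}\bigl((U^j)^*\otimes S\bigr)\,\beta_{n-j}(X).
\end{equation}
They also obey rule $(*)$. Indeed, in the situation of $(*)$, the long exact sequences give
\begin{equation}\label{eq-recursion}
\beta_n(Y)\leq\beta_{n-N}(Y)+\beta_{n-1}(U_1)+\beta_n(U_2),
\end{equation}
and summing this inequality raises the degree of the bound by at most one. By Lemma~\ref{lem-generation}, $\beta_n(\un)$ is polynomially bounded. By induction on the length, so is the dimension of $\Ext^n_\bb(X,\un)$ for each $X\in\bb$.

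Now let $\cc$ be any finite tensor category. Its center $\zz(\cc)$ is a braided finite tensor category. The forgetful functor $\zz(\cc)\to\cc$ is a surjective tensor functor, so it is exact and preserves projective objects, that is, injective objects (see \cite[Section 7.13 and Theorem 6.1.16]{EGNO}). Its left adjoint sends $X$ to the free module $\mathsf{Z}(X)$ over the central Hopf monad~\cite{BV}. Taking an injective resolution of $\un$ in $\zz(\cc)$, we get
\begin{equation}\label{eq-center}
\Ext^n_\cc(X,\un)\cong\Ext^n_{\zz(\cc)}(\mathsf{Z}(X),\un).
\end{equation}
By the braided case, there are $a,r$ such that $\dim_\kk\Ext^n_\cc(X,\un)\leq a(n+1)^r$ for each of the finitely many simple objects $X$ of $\cc$. For arbitrary $X,Y\in\cc$, we have $\Ext^n_\cc(X,Y)\cong\Ext^n_\cc(Y^*\otimes X,\un)$, and $Y^*\otimes X$ has length at most $\FP(X)\FP(Y)$. The theorem follows. \qed

\subsection{Proof of Corollary~\ref*{cor-Hopf}}\label{proof-Hopf}
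Suppose that the statement fails for some $d$. Then for each $i\geq1$ there is a Hopf algebra $H_i$ of dimension $d$, over a field $K_i$ of characteristic zero or greater than $i$, which violates the bound $i(n+1)^i$. Extending scalars, we may take $K_i$ algebraically closed. The ultraproduct $H$ of the $H_i$ along a nonprincipal ultrafilter is a Hopf algebra of dimension $d$ over an algebraically closed field of characteristic zero. Its Drinfeld double $D(H)$ is the ultraproduct of the $D(H_i)$.

Apply Lemma~\ref{lem-generation} to the category of finite dimensional $D(H)$-modules. Each rule defining $\PP$ has finitely many premises. So $\un$ is obtained from acyclic complexes and projective modules in finitely many steps, each being a shift, a cone, a retract up to homotopy, a tensor product with a complex, or an application of $(*)$. These steps involve finitely many modules, chain maps, and homotopies. They are described by finitely many matrices subject to first order conditions. By \L o\'s's theorem, the same steps can be carried out over $D(H_i)$ for infinitely many $i$, with complexes of the same dimensions and in the same degrees.

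At each step, the polynomial bound found in Section~\ref{proof-main} depends only on the earlier bounds, on $d$, and on these dimensions and degrees; see \eqref{eq-tensor} and \eqref{eq-recursion}. Hence a single polynomial bounds $\beta_n(\un)$ over $D(H_i)$ for infinitely many $i$. The module $\mathsf{Z}(\un)$ has dimension $d$. By \eqref{eq-center}, a single polynomial bounds the dimension of $\Ext^n_{H_i}(K_i,K_i)$ for these $i$. This contradicts the choice of the $H_i$. \qed

\begin{thebibliography}{CGPV2}

\bibitem[AAPW]{AAPW} Andruskiewitsch, N., Angiono, I., Pevtsova, J., Witherspoon, S., \emph{Cohomology rings of finite-dimensional pointed Hopf algebras over abelian groups}, Res. Math. Sci. 9 (2022), Paper No. 12.

\bibitem[Ba]{Ba} Balmer, P., \emph{Nilpotence theorems via homological residue fields}, Tunis. J. Math. 2 (2020), 359--378.

\bibitem[BKS]{BKS} Balmer, P., Krause, H., Stevenson, G., \emph{Tensor-triangular fields: ruminations}, Selecta Math. (N.S.) 25 (2019), Paper No. 13.

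\bibitem[BPW]{BPW} Bergh, P. A., Plavnik, J., Witherspoon, S., \emph{Support varieties for finite tensor categories: complexity, realization, and connectedness}, J. Pure Appl. Algebra 225 (2021), 106705.

\bibitem[BV]{BV} Brugui\`eres, A., Virelizier, A., \emph{Quantum double of Hopf monads and categorical centers}, Trans. Amer. Math. Soc. 364 (2012), 1225--1279.

\bibitem[CGPV1]{CGPV1} Costantino, F., Geer, N., Patureau-Mirand, B., Virelizier, A., \emph{Chromatic maps for finite tensor categories}, arXiv:2305.14626.

\bibitem[CGPV2]{CGPV2} Costantino, F., Geer, N., Patureau-Mirand, B., Virelizier, A., \emph{Non compact (2+1)-TQFTs from non-semisimple spherical categories}, arXiv:2302.04509.

\bibitem[CDGG]{CDGG} Creutzig, T., Dimofte, T., Garner, N., Geer, N., \emph{A QFT for non-semisimple TQFT}, Adv. Theor. Math. Phys. 28 (2024), 161--405.

\bibitem[De]{De} Deligne, P., \emph{Cat\'egories tensorielles}, Mosc. Math. J. 2 (2002), 227--248.

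\bibitem[DS]{DS} Duflo, M., Serganova, V., \emph{On associated variety for Lie superalgebras}, arXiv:math/0509198.

\bibitem[EGNO]{EGNO} Etingof, P., Gelaki, S., Nikshych, D., Ostrik, V., \emph{Tensor categories}, Mathematical Surveys and Monographs 205, American Mathematical Society, 2015.

\bibitem[EO]{EO} Etingof, P., Ostrik, V., \emph{Finite tensor categories}, Mosc. Math. J. 4 (2004), 627--654.

\bibitem[EP]{EP} Etingof, P., Penneys, D., \emph{Rigidity of non-negligible objects of moderate growth in braided categories}, arXiv:2412.17681.

\bibitem[FS]{FS} Friedlander, E., Suslin, A., \emph{Cohomology of finite group schemes over a field}, Invent. Math. 127 (1997), 209--270.

\bibitem[GK]{GK} Ginzburg, V., Kumar, S., \emph{Cohomology of quantum groups at roots of unity}, Duke Math. J. 69 (1993), 179--198.

\bibitem[HS]{HS} Hopkins, M., Smith, J., \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998), 1--49.

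\bibitem[LL]{LL} Lentner, S., Lochmann, A., \emph{Factorization of graded traces on Nichols algebras}, Axioms 6 (2017), Paper No. 32.

\bibitem[LMSS]{LMSS} Lentner, S., Mierach, S., Schweigert, C., Sommerh\"auser, Y., \emph{Hochschild cohomology, modular tensor categories, and mapping class groups I}, SpringerBriefs in Mathematical Physics, Springer, 2023.

\bibitem[MPSW]{MPSW} Mastnak, M., Pevtsova, J., Schauenburg, P., Witherspoon, S., \emph{Cohomology of finite-dimensional pointed Hopf algebras}, Proc. Lond. Math. Soc. 100 (2010), 377--404.

\bibitem[Mat]{Mat} Mathew, A., \emph{Residue fields for a class of rational $E_\infty$-rings and applications}, J. Pure Appl. Algebra 221 (2017), 707--748.

\bibitem[Maz]{Maz} Mazza, C., \emph{Schur functors and motives}, $K$-Theory 33 (2004), 89--106.

\bibitem[Mc]{Mc} McRae, R., \emph{Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras}, arXiv:2611.17732.

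\bibitem[MSWY]{MSWY} M\"uller, L., Schweigert, C., Woike, L., Yang, Y., \emph{The Lyubashenko modular functor for Drinfeld centers via non-semisimple string-nets}, arXiv:2312.14010.

\bibitem[Ne]{Ne} Negron, C., \emph{3-dimensional TQFTs from derived categories of quantum group representations}, arXiv:2608.10285.

\bibitem[NP]{NP} Negron, C., Plavnik, J., \emph{Cohomology of finite tensor categories: duality and Drinfeld centers}, Trans. Amer. Math. Soc. 375 (2022), 2069--2112.

\bibitem[SW]{SW} Schweigert, C., Woike, L., \emph{Homotopy coherent mapping class group actions and excision for Hochschild complexes of modular categories}, Adv. Math. 386 (2021), 107814.

\bibitem[SV]{SV} \c{S}tefan, D., Vay, C., \emph{The cohomology ring of the 12-dimensional Fomin--Kirillov algebra}, Adv. Math. 291 (2016), 584--620.

\end{thebibliography}
\end{document}
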